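# Strichartz estimates for critical electromagnetic wave equations on manifolds with quadratic curvature decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global-in-time Strichartz estimates without loss, endpoint included, for the wave equation on manifolds of dimension $n\ge3$ whose curvature decays like $r^{-2}$, with large scaling-critical electromagnetic potentials. The metric need not be homogeneous, and it need not converge to a cone at infinity. The main assumption is that the radial curvature is at most $\kappa r^{-2}$ with $\kappa<1/4$. We show that both the constant $1/4$ and the quadratic rate are sharp. Under a slightly stronger bound we also obtain the endpoint estimate for the Schrödinger equation.

**Key words:** Strichartz estimates, quadratic curvature decay, critical electromagnetic potentials, conic manifolds, outgoing parametrix.

## 1. Introduction and main results

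Global Strichartz estimates on a curved space are usually proved by comparing the space with a fixed model at infinity. Jia and Zhang [JZ] treated scaling-critical potentials on a product cone, assuming that the potentials are exactly homogeneous and that the cross section satisfies a non-focusing condition. In this paper the metric, the magnetic field and the electric potential are all scaling critical, and none of them is homogeneous or has a limit.

### 1.1. Background and motivation

The bound $|B|\lesssim r^{-2}$ on a magnetic field has a metric counterpart, the bound $|\mathrm{Rm}|\lesssim r^{-2}$ on the curvature. Manifolds satisfying it may have many tangent cones at infinity, or polynomial volume growth of any large degree. On $\mathbb R^n$ it allows metrics that are homogeneous of degree zero at infinity.

It is proposed in [JZ] that focusing of geodesics is the obstruction to dispersion. In the present class, focusing has a precise threshold. The Jacobi equation $J''+\kappa r^{-2}J=0$ is oscillatory exactly when $\kappa>1/4$. Above this value a beam can refocus on infinitely many dyadic scales. Below it, outgoing rays separate faster than $r^{1/2}$, which is the width of the narrowest beam at frequency one. We show that this threshold governs the Strichartz estimates for the wave equation.

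### 1.2. The setup

Let $(X,g)$ be a connected smooth Riemannian manifold of dimension $n\ge3$. Let $A$ be a smooth real one-form, $B=dA$, and $V$ a smooth real function. We write $\nabla$ for the Levi-Civita connection coupled with $A$, and set
$$H=\nabla^*\nabla+V .$$
We make four assumptions.

**(H1)** $X$ contains $(a,\infty)_r\times Y$, with $Y$ closed, on which $g=dr^2+h_r$. One of the following holds.

- $a=0$ and this set is all of $X$.
- $a>0$, $X$ is complete and non-trapping, and the complement is a smooth compact domain. We call it the core and put $r=a$ on it.

**(H2)** For all $k\ge0$,
$$|\nabla^k\mathrm{Rm}|+|\nabla^kB|+|\nabla^kV|\le C_kr^{-2-k},$$
and the injectivity radius is at least $c_0r$.

**(H3)** For some $\kappa<1/4$ and all $r>a$, every plane containing $\partial_r$ has sectional curvature at most $\kappa r^{-2}$. Moreover $\mathrm{Hess}\,r\ge\frac1{2r}$ on $\partial_r^\perp$ for $r$ close to $a$.

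**(H4)** $H\ge c_1r^{-2}$ on $C_c^\infty(X)$ for some $c_1>0$.

The last condition in (H3) holds at a pole and at a conic tip. No constant in (H2) is assumed small. We use the Friedrichs extension of $H$ and put $\|f\|_{\dot H^s}=\|H^{s/2}f\|_{2}$.

A negative potential can restrict the range of Lebesgue exponents. This restriction is recorded by the Bernstein inequality
$$\|\mathbf 1_{[0,\lambda]}(\sqrt H)\|_{L^2\to L^p}\le C\lambda^{n(\frac12-\frac1p)},\qquad\lambda>0.\tag{$B_p$}$$
It always holds for $2\le p\le\frac{2n}{n-2}$. If $V\ge0$, then (H4) and every $(B_p)$ follow from the other assumptions (Lemma 2.1).

### 1.3. Main results

We write $(q,p)\in\Lambda_s$, and call the pair admissible, if
$$2\le q,p<\infty,\qquad\frac2q\le(n-1)\Big(\frac12-\frac1p\Big),\qquad s=n\Big(\frac12-\frac1p\Big)-\frac1q .$$
The pair is sharp if the middle relation is an equality.

**Theorem 1.1 (Wave equation).** Assume (H1)–(H4), and let $(q,p)\in\Lambda_s$. The estimate
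$$\|e^{\pm it\sqrt H}f\|_{L^q(\mathbb R;L^p(X))}\le C\|f\|_{\dot H^s}\tag{1.1}$$
holds if and only if $(B_p)$ holds. If $(\tilde q,\tilde p)\in\Lambda_{1-s}$ and both $(B_p)$ and $(B_{\tilde p})$ hold, then
$$\Big\|\int_{\tau<t}\frac{\sin((t-\tau)\sqrt H)}{\sqrt H}F(\tau)\,d\tau\Big\|_{L^qL^p}\le C\|F\|_{L^{\tilde q'}L^{\tilde p'}}.\tag{1.2}$$

**Theorem 1.2 (Schrödinger equation).** Assume (H1)–(H4) with $\kappa<\frac14-\frac1{4(n-1)^2}$. Then
$$\|e^{-itH}f\|_{L^q(\mathbb R;L^p(X))}\le C\|f\|_2\qquad\text{whenever } 2\le q\le\infty,\ \ \tfrac2q+\tfrac np=\tfrac n2 .\tag{1.3}$$

**Corollary 1.3.** For the Laplacian, (1.1) and (1.2) hold for all admissible pairs on each of the following spaces.

**(a)** Any product cone $C(Y)$.

**(b)** Any complete simply connected manifold that satisfies (H2) with $r=d(o,\cdot)$, and in which the following holds for some $\kappa<1/4$: along every unit speed geodesic $\gamma$ from $o$, the planes containing $\dot\gamma(\sigma)$ have curvature at most $\kappa\sigma^{-2}$. This includes every Cartan–Hadamard manifold with $|\nabla^k\mathrm{Rm}|\le C_k\langle r\rangle^{-2-k}$ for all $k$.

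**(c)** $(\mathbb R^n,g)$, where $|\partial^\alpha(g_{ij}-\delta_{ij})|\le C_\alpha\langle x\rangle^{-|\alpha|}$ for all $\alpha$, and $C_\alpha$ is small for $|\alpha|\le2$.

**(d)** Any non-trapping asymptotically conic manifold without boundary, in the long-range sense of [BM].

The estimate (1.3) holds in cases (a), (c), (d) and in the Cartan–Hadamard case.

The two curvature assumptions cannot be relaxed.

**Theorem 1.4 (Optimality).** Let $n\ge3$.

**(i)** For every $\kappa>1/4$ there is a non-trapping metric on $\mathbb R^n$ that satisfies the assumptions of Corollary 1.3(b) with this $\kappa$, and for which (1.1) fails for every sharp pair.

**(ii)** Let $\Omega(r)\ge1$ tend to infinity, however slowly. There is a Cartan–Hadamard manifold with $|\nabla^k\mathrm{Rm}|\le C_k\Omega(r)\langle r\rangle^{-2-k}$ for all $k$, on which (1.1) and (1.3) fail for every pair with $q<\infty$.

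**Remark 1.5.** The operators of [JZ] satisfy (H1)–(H4) with $\kappa=0$ for every cross section, and $(B_p)$ holds for $p<p(\alpha)$ by [JZ, Section 2.4]. So for finite exponents Theorem 1.1 contains their Strichartz estimates, without the non-focusing condition.

**Remark 1.6.** We do not decide the case $\kappa=1/4$, and we do not claim that the constant in Theorem 1.2 is optimal.

### 1.4. Literature review

On product cones with inverse-square potentials, Strichartz estimates are due to Zhang and Zheng [ZZ]. Homogeneous magnetic potentials were added in [JZ], and the effect of focusing on pointwise decay is studied in [JZ2]. For asymptotically conic manifolds see Hassell and Zhang [HZ], Zhang [Z], and Bouclet and Mizutani [BM]. In all of these works the metric converges to a cone. Banica and Duyckaerts [BD] treat radial solutions on rotationally symmetric manifolds.

On $\mathbb R^n$, Tataru [T2] and Metcalfe and Tataru [MT] allow time-dependent $C^2$ metrics, under a bound on
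$$\sum_j\ \sup_{|x|\sim2^j}\big(|g-\delta|+|x||\partial g|+|x|^2|\partial^2g|\big).$$
For smooth static metrics, Corollary 1.3(c) replaces this sum by a supremum.

Ito and Skibsted [IS] developed $L^2$ scattering theory without prescribed asymptotics. They assume $\mathrm{Hess}\,r^2\ge(1+\delta)g$ and a bound on $\nabla\Delta r$, and they note that a radial curvature bound with $\kappa<1/4$ implies the first condition. So the threshold already appears in their work. We are not aware of Strichartz estimates in that generality.

We borrow several ideas. Building only an outgoing parametrix and placing its error in the dual local energy space comes from [T2, MT]. The splitting into incoming and outgoing waves is also used in [HZ, BM]. The weighted energy on spheres in Section 3 is that of Cardoso and Vodev [CV] and Datchev [D]. The first counterexample uses Gaussian beams [R].

The new point is that the parametrix is not compared with any model. We continue the Hadamard parametrix to infinity in a symbol class of scale $R^{1-b}r^b$ with $b>1/2$. The excess of $b$ over $1/2$ makes the errors summable, and it makes different dyadic shells almost orthogonal.

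### 1.5. The structure of this paper

Section 2 contains the geometric estimates and Section 3 the local energy estimates. The parametrix is constructed in Section 4. Theorems 1.1 and 1.2 and Corollary 1.3 are proved in Section 5, and Theorem 1.4 in Section 6.

Replacing $(g,V)$ by $(\lambda^2g,\lambda^{-2}V)$ replaces $(H,r,a)$ by $(\lambda^{-2}H,\lambda r,\lambda a)$ and preserves all the assumptions. **All constants in Sections 2–5 are uniform over this family.** It therefore suffices to work at frequency one. We write $\nabla_r$ and $\nabla_\perp$ for the radial and tangential parts of $\nabla$.

## 2. Some geometric tools

### 2.1. The distance function

We may assume $\kappa>0$. Put $\beta=\frac12+\sqrt{1/4-\kappa}\in(\frac12,1)$. The tensor $S=\mathrm{Hess}\,r$ satisfies the Riccati equation
$$\nabla_rS+S^2+\mathrm{Rm}(\cdot,\partial_r)\partial_r=0 .$$
If $y'+y^2+\kappa r^{-2}=0$ and $y(\rho)=\frac1{2\rho}$, then $ry$ increases to $\beta$ as $r/\rho\to\infty$. Riccati comparison therefore gives the lower bound in
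$$\beta/r\le S\le C/r\qquad\text{on }\partial_r^\perp,\quad r>a.\tag{2.1}$$
When $a>0$ we first increase $\kappa$ slightly and enlarge the core. The upper bound follows by comparison on $[r/2,r]$, using (H2), and by compactness near the core.

**Lemma 2.1.** Under (H1)–(H4), $(B_p)$ holds for $2\le p\le\frac{2n}{n-2}$. If $V\ge0$, then (H1)–(H3) imply (H4) and $(B_p)$ for all $p\ge2$.

*Proof.* By (2.1), $\mathrm{div}(r^{-1}\partial_r)\ge((n-1)\beta-1)r^{-2}$, and this constant is positive. Integrate against $|u|^2$ over $\{r>a\}$; the boundary term has a favorable sign. With the diamagnetic inequality, and the Poincaré inequality near the core, we get $\|u/r\|_2\lesssim\|\nabla u\|_2$. This proves (H4) for $V\ge0$.

In general, (H2) and (H4) give
$$\|\nabla u\|_2^2+\|u/r\|_2^2\lesssim\langle Hu,u\rangle.\tag{2.2}$$
Summing local Sobolev inequalities over balls of radius $cr$ gives $\|u\|^2_{2n/(n-2)}\lesssim\langle Hu,u\rangle$. This proves the first claim.

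If $V\ge0$, then $|e^{-tH}f|\le e^{t\Delta}|f|$. The Sobolev inequality for $-\Delta$ implies $\|e^{t\Delta}\|_{2\to\infty}\lesssim t^{-n/4}$ [Da, Theorem 2.4.2], which gives every $(B_p)$. ∎

The assumptions do not give $|\nabla\Delta r|\lesssim r^{-2}$. The next lemma is a substitute. Put $\delta=(2\beta-1)/4$.

**Lemma 2.2.** For every $\epsilon>0$ we can write $\Delta r=m_1+m_2$ on $\{r>a\}$, with
$$|m_1|\le Cr^{-1},\qquad|m_2|\le\epsilon r^{-1}\langle r\rangle^{-\delta},\qquad|\nabla m_1|\le C_\epsilon r^{-2}\langle r\rangle^{1/2}.$$

*Proof.* For $\rho>a$, let $S_\rho$ solve the Riccati equation for $r\ge\rho$, with $S_\rho=\rho^{-1}$ on $\partial_r^\perp$ at $r=\rho$. It satisfies (2.1). The difference $D=S-S_\rho$ solves $\nabla_rD+SD+DS_\rho=0$, so
$$|D|\lesssim r^{-1}(\rho/r)^{2\beta-1}.$$
The tensor $Z=\nabla S_\rho$ solves $\nabla_rZ+\mathcal LZ=O(r^{-3})$. Here $\mathcal L\ge0$ is the sum of the actions of $S,S_\rho,S_\rho$ on the three slots. Hence the initial bound $|Z|\lesssim\rho^{-2}$ persists.

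For $\rho\le a$ put $S_\rho=S$. The same estimates hold, starting from $r=a$.

On $r\sim2^j$ take $\rho=\epsilon'2^j\langle2^j\rangle^{-1/4}$ with $\epsilon'$ small. Define $m_1$ by patching the functions $\mathrm{tr}\,S_\rho$ with a dyadic partition of unity. ∎

### 2.2. Outgoing geodesics

Fix $\frac12<b<b_1<\beta$, and put $\nu=b-\frac12$ and $\kappa_1=b_1(1-b_1)>\kappa$. Let $R=r(y)\ge2a$. A unit speed geodesic from $y$ is called outgoing if its initial angle with $\partial_r$ is less than $\vartheta$. We denote its arclength by $d$ and put $\varrho=R+d$.

**Lemma 2.3.** If $\vartheta$ is small enough, the following hold.

**(i)** The angle between an outgoing geodesic and $\partial_r$ is $O(\vartheta(R/r)^\beta)$, and $r=\varrho+O(\vartheta^2R)$.

**(ii)** An outgoing geodesic from $y$ to $x$ stays within distance $C\vartheta r$ of the radial ray through $x$.

**(iii)** The map $\exp_y$ is a diffeomorphism from the cone of outgoing directions onto an open set $\mathcal U_y$. On this set $\mathrm{Hess}\,d\ge b_1/\varrho$ on $(\nabla d)^\perp$.

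*Proof.* Let $\theta$ be the angle. Then $\dot r=\cos\theta$ and $\ddot r\ge\beta r^{-1}\sin^2\theta$, so $r^\beta\sin\theta$ is non-increasing. Since $2\beta>1$, we have $\int\theta^2dr\lesssim\vartheta^2R$. This proves (i).

By (2.1), $h_\rho\le(\rho/r)^{2\beta}h_r$ for $\rho\le r$. Project the part of the geodesic beyond radius $\rho$ to $Y$. Its $h_\rho$-length is at most
$$C\int_\rho^\infty(\rho/r)^\beta\,\vartheta\,(R/r)^\beta\,dr\lesssim\vartheta R^\beta\rho^{1-\beta}\le\vartheta\rho .$$
This proves (ii).

By (i), (H2) and (H3), planes tangent to the geodesic have curvature at most $\kappa_1\varrho^{-2}$. Comparison with the solution $b_1/\varrho$ of the scalar Riccati equation excludes conjugate points and gives the Hessian bound.

It remains to prove injectivity. Let $\gamma_1,\gamma_2$ be outgoing geodesics from $y$ to $x$, parametrized affinely by $0\le\sigma\le r(x)-R$. Then
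$$\dot\gamma_i=\partial_r+O(\vartheta),\qquad r(\gamma_i)=(R+\sigma)(1+O(\vartheta^2)).$$
By (ii), $D(\sigma)=\mathrm{dist}(\gamma_1(\sigma),\gamma_2(\sigma))\lesssim\vartheta(R+\sigma)$. This is less than the injectivity radius.

Where $D>0$, let $E$ be the unit tangent of the short geodesic from $\gamma_1(\sigma)$ to $\gamma_2(\sigma)$. Let $J$ be the Jacobi field along it with boundary values $\dot\gamma_i$. By (H2) and (2.1), $J=\partial_r+O(\vartheta)$. The second variation formula gives
$$D''\ge-\int_0^D\langle\mathrm{Rm}(J,E)E,J\rangle\ge-\kappa_1(R+\sigma)^{-2}D .$$
The corresponding equation has the positive solution $(R+\sigma)^{b_1}$, and $D$ vanishes at both ends. By the maximum principle, $D\equiv0$. ∎

### 2.3. The transport equations

Fix $c>0$ and work on $\mathcal U_y\cap\{d\ge cR\}$. Let $T=\nabla d$, and let $\Theta$ be the volume density in polar coordinates centered at $y$. Put
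$$\ell=R^{1-b}\varrho^b\le\varrho .$$
We write $u\in\mathcal S(w)$ if $|\nabla^ku|\lesssim_kw\,\ell^{-k}$ for all $k\ge0$.

**Lemma 2.4.** We have $\Theta\gtrsim\ell^{n-1}$ and $\nabla\log\Theta\in\mathcal S(\ell^{-1})$. If $\nabla_Tu=F\in\mathcal S(\ell^{-2})$ and $u$ vanishes for $d\le2cR$, then $u\in\mathcal S(R^{-1})$.

*Proof.* Put $\mathsf S=\mathrm{Hess}\,d$. Comparison gives $|\mathsf S|\lesssim\varrho^{-1}$. The lower bound on $\Theta$ follows from $T\log\Theta=\Delta d\ge(n-1)b_1/\varrho$. For $d\sim cR$, all the derivative bounds below follow from (H2).

Let $\mathcal R=(\mathrm{Rm},B)$, and let $*$ denote contractions. For a tensor field $U$, the Ricci identity gives
$$(\nabla_T+\mathsf S_k)\nabla^kU=\nabla^k\nabla_TU+\sum_{j=1}^{k-1}\nabla^j\mathsf S*\nabla^{k-j}U+\sum_{i+j+l=k-1}\nabla^i\mathcal R*\nabla^jT*\nabla^lU.\tag{2.3}$$
Here $\mathsf S_k$ is the sum of the actions of $\mathsf S$ on the $k$ new slots. It preserves the components orthogonal to $T$, and on them $\mathsf S_k\ge kb_1/\varrho$. A component with $T$ in one of the new slots equals $\nabla_T\nabla^{k-1}U$ up to curvature terms. It is therefore controlled by (2.3) at order $k-1$.

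We first show by induction that $\mathsf S\in\mathcal S(\varrho^{-1})$. Use $\nabla_T\mathsf S=-\mathsf S^2-\mathrm{Rm}(\cdot,T)T$. The top order terms coming from $\mathsf S^2$ act on the two original slots. So the part $Z$ of $\nabla^k\mathsf S$ orthogonal to $T$ satisfies
$$T|Z|+(k+2)b_1\varrho^{-1}|Z|\lesssim\varrho^{-2}\ell^{-k}.$$
Since $(k+2)b_1>1+kb$, integration gives $|Z|\lesssim\varrho^{-1}\ell^{-k}$. The tensor $\nabla^k\mathsf S=\nabla^{k+2}d$ is symmetric up to curvature terms. Its other components are therefore $O(\varrho^{-2}\ell^{1-k})$, which closes the induction.

Next let $U$ be a bounded section with $\nabla_TU\in\mathcal S(\varrho^{-1})$. By induction on $k\ge1$, the right side of (2.3) is $O(\varrho^{-1}\ell^{-k})$. Since $b_1>b$, the part of $\nabla^kU$ orthogonal to $T$ is $O(\ell^{-k})$. The other components are $O(\varrho^{-1}\ell^{1-k})$. Hence $U\in\mathcal S(1)$.

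For an uncharged scalar function the terms with $l=0$ are absent, so boundedness is not needed to estimate the derivatives. This covers $U=\log\Theta$.

Finally, $2b>1$ gives $R\ell^{-2}\le\varrho^{-1}$ and $\int_R^\infty R\ell^{-2}d\varrho\lesssim1$. So the argument applies to $U=Ru$. ∎

## 3. The local energy estimates

Choose $k_0$ with $2^{k_0}\sim C(1+a)$, where $C$ is a large constant. Put $X_{k_0}=\{r\le2^{k_0+1}\}$, and $X_k=\{2^k<r\le2^{k+1}\}$ for $k>k_0$. Define
$$\|u\|_{LE}=\|u/r\|_2+\|r^{-1/2}\nabla_\perp u\|_{L^2(X\setminus X_{k_0})}+\sup_k2^{-k/2}\|(u,\nabla u)\|_{L^2(X_k)},$$
$$\|G\|_{LE^*}=\sum_k2^{k/2}\|G\|_{L^2(X_k)} .$$

**Proposition 3.1.** Let $\lambda\in[\frac12,4]$, let $u$ be in the domain of $H$, and put $G=(H-\lambda^2)u$. Then
$$\|u\|_{LE}^2\lesssim\mathcal I:=\int|G|(|u|+|\nabla u|)+2^{k_0}\|G\|_{L^2(X_{k_0})}^2.\tag{3.1}$$

*Proof.* After a bounded rescaling we may take $\lambda=1$. Let $E(\Omega)=\int_\Omega\big(|\nabla u|^2+(1+r^{-2})|u|^2\big)$.

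**Step 1: the inner region.** Let $r_0=\max(a,r_*)$, where $r_*>0$ is small and fixed. We claim that
$$E(r\le2r_0)\lesssim E(4r_0\le r\le8r_0)+r_0^2\|G\|^2_{L^2(r\le8r_0)}.\tag{3.2}$$

Suppose first that $a\le r_*$. Take a cutoff $\chi_1$ equal to $1$ for $r\le4r_0$ and to $0$ for $r\ge8r_0$. Then
$$\langle H\chi_1u,\chi_1u\rangle-\|\chi_1u\|_2^2=\mathrm{Re}\langle G,\chi_1^2u\rangle+\|u\nabla\chi_1\|_2^2 .$$
For small $r_*$, the claim follows from (2.2).

If $a>r_*$, rescale so that $a=1$. The metric is then fixed, and the frequency $\lambda$ is at least $r_*$. The claim becomes
$$\|(\lambda u,\nabla u)\|_{L^2(r\le2)}\lesssim\|(\lambda u,\nabla u)\|_{L^2(4\le r\le8)}+\|(H-\lambda^2)u\|_{L^2(r\le8)}.$$
For large $\lambda$ this follows from the semiclassical elliptic and propagation estimates [DZ, Theorems E.33 and E.47], because every geodesic from $\{r\le4\}$ reaches $\{5<r<6\}$. For bounded $\lambda$ we argue by contradiction. A sequence violating the estimate, normalized in $H^1(r\le5)$, would converge along a subsequence to a nonzero solution vanishing on $\{4<r<7\}$. This contradicts unique continuation.

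**Step 2: the energy on spheres.** Let $\chi$ vanish for $r\le r_0$ and equal $1$ for $r\ge2r_0$. For a weight $\phi(r)$ with $\psi=\phi'\ge0$, put
$$\mathcal D=\nabla_r+\tfrac12m_1,\qquad v=e^\phi\chi u,\qquad z=\mathcal Dv,\qquad G_1=e^\phi(H-1)\chi u .$$
Let $\mu=C_\epsilon r^{-2}\langle r\rangle^{1/2}$. By Lemma 2.2, $H=-\mathcal D^2-m_2\mathcal D+\nabla_\perp^*\nabla_\perp+O(\mu)$. Hence
$$\mathcal Dz-\nabla_\perp^*\nabla_\perp v+\langle\psi\rangle^2v=2\psi z+\psi'v-m_2(z-\psi v)+O(\mu)v-G_1 .$$
Using $L^2$ norms on the level sets of $r$, define
$$\mathcal F=\|z\|^2-\|\nabla_\perp v\|^2+\langle\psi\rangle^2\|v\|^2,\qquad\mathcal N=\|z\|^2+\|\nabla_\perp v\|^2+\langle\psi\rangle^2\|v\|^2 .$$
We have the identities
$$\tfrac d{dr}\|f\|^2=2\mathrm{Re}\langle\mathcal Df,f\rangle+\langle m_2f,f\rangle,\qquad\mathcal D\nabla_\perp v=\nabla_\perp z-S\nabla_\perp v+O(\mu)v .$$
Dropping the term $4\psi\|z\|^2\ge0$ and using (2.1), we obtain
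$$\mathcal F'\ge\frac{2\beta}r\|\nabla_\perp v\|^2-C\Big(|m_2|+|\psi'|+\frac\mu{\langle\psi\rangle}\Big)\mathcal N-2|\langle G_1,z\rangle| .\tag{3.3}$$

**Step 3: the weights.** Choose in turn $\epsilon$ small, $R_*\ge1$ large and $L$ large. Set
$$\tau=L/r_0,\qquad R_0=\max(8r_0,R_*),\qquad R_1=R_0e^{\tau/\epsilon},$$
$$\psi=\big(\tau-\epsilon\log_+(r/R_0)\big)_+,\qquad\phi=\int_0^r\psi,\qquad\varpi=r^{-1}\min\big(1,(R_1/r)^\delta\big).$$
Let $w'=\varpi w$ with $w(r_0)=1$. Since $r_0\ge r_*$, the quantities $\phi$, $w$ and $R_1/r_0$ are bounded in terms of $L$.

Each of the three terms in the bracket in (3.3) is at most $\epsilon\varpi$ for $r\ge r_0$. For the third term, use $\mu\lesssim r^{-3/2}$ when $r\ge R_*$, and $\psi=L/r_0$ when $r\le R_*$. Since $2\beta/r-\varpi\ge(2\beta-1)/r$, it follows that
$$(w\mathcal F)'\ge c\,w\big(\varpi\mathcal N+r^{-1}\|\nabla_\perp v\|^2\big)-2w|\langle G_1,z\rangle| .$$

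Integrate this over $(r_0,\infty)$. There are no boundary terms, because $\mathcal N\in L^1(dr)$ and $\chi$ vanishes at $r_0$. On $r\le8r_0$ we have $\phi=Lr/r_0$. Therefore
$$\int_{r_0}^\infty\big(\varpi\mathcal N+r^{-1}\|\nabla_\perp v\|^2\big)dr+\frac{e^{8L}}{r_0}E(4r_0\le r\le8r_0)\le C_L\mathcal I+\frac{CLe^{4L}}{r_0}E(r\le2r_0),$$
where the last term comes from $[H,\chi]$ and $C$ is independent of $L$. For large $L$ it is absorbed by (3.2). This bounds the first two terms of $\|u\|_{LE}$, and also the third for $2^k\lesssim R_1$.

Finally, integrating (3.3) from $r$ to $\infty$ gives $\mathcal F(r)\lesssim\mathcal I$ for $r\ge R_1$. Thus $\mathcal N\le C\mathcal I+2\|\nabla_\perp v\|^2$ there. Averaging over dyadic intervals completes the proof. ∎

From now on $\omega(\lambda)=\lambda$ for the wave equation and $\omega(\lambda)=\lambda^2$ for the Schrödinger equation. Put $U(t)=e^{-it\omega(\sqrt H)}$.

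**Corollary 3.2.** Let $f=\mathbf 1_{[1,2]}(\sqrt H)f$. Then $u=U(t)f$ satisfies $\|u\|_{LE}\lesssim\|f\|_2$, where each $L^2$ norm in $LE$ is now taken over space-time.

*Proof.* Let $\|\Gamma\cdot\|$ be one of the Hilbert seminorms in $LE$, and let $I\subset[1,2]$ be an interval. If $|I|\le2^{-k_0}$, then (3.1) gives $\|\Gamma\mathbf 1_I(\sqrt H)\|^2\lesssim|I|$. This extends to longer intervals by subdivision. By Kato's theorem [RS, Theorem XIII.25], such a bound implies $\int\|\Gamma U(t)f\|^2dt\lesssim\|f\|_2^2$. ∎

Call $v\in H^2_{\rm loc}$ *outgoing* if it is supported away from $X_{k_0}$ and
$$\sup_k2^{-k/2}\|v\|_{L^2(X_k)}<\infty,\qquad2^{-k/2}\|\nabla v-i\lambda v\,dr\|_{L^2(X_k)}\to0 .$$
Let $\chi_\rho=\chi_0(r/\rho)$, where $\chi_0$ is non-increasing, compactly supported and equal to $1$ near $0$.

**Lemma 3.3.** Let $v$ be outgoing and $G=(H-\lambda^2)v\in LE^*$. Then, as $\rho\to\infty$,
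$$\rho\,\|[H,\chi_\rho]v\|_2^2\le-C\,\mathrm{Im}\langle G,v\rangle+o(1),\tag{3.4}$$
with $\mathrm{Im}\langle G,v\rangle\le0$. Moreover $\|v\|_{LE}\lesssim\|G\|_{LE^*}$.

*Proof.* Integration by parts gives
$$\mathrm{Im}\langle G,\chi_\rho v\rangle=\mathrm{Im}\int\chi_\rho'\,\nabla_rv\,\bar v=-\lambda\int|\chi_\rho'||v|^2+o(1).$$
Also $[H,\chi_\rho]v=-2i\lambda\chi_\rho'v+o(\rho^{-1/2})$ in $L^2$. This proves (3.4).

Apply (3.1) to $\chi_\rho v$ and let $\rho\to\infty$. We get $\|v\|_{LE}\lesssim\|G\|_{LE^*}+|\langle G,v\rangle|^{1/2}$, and the last term is absorbed. ∎

## 4. The outgoing parametrix

### 4.1. Microlocalization

Fix $0<\eta\ll\vartheta$. For $k\ge k_0+2$ put $R=2^k$, and choose a maximal $\eta R$-separated set $\{y_\alpha\}_{\alpha\in\mathcal A_k}$ in $X_k$. The balls $B_\alpha=B(y_\alpha,6\eta R)$ have bounded overlap.

Choose cutoffs $\chi_\alpha$ supported in $B(y_\alpha,2\eta R)$, with $\sum\chi_\alpha=1$ for $r\ge2^{k_0+3}$. Choose $\tilde\chi_\alpha$ supported in $B(y_\alpha,3\eta R)$ and equal to $1$ near the support of $\chi_\alpha$. All cutoffs are smooth at scale $R$.

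On $B_\alpha$ we use normal coordinates $(x_1,x')$ with $\partial_1=\partial_r$ at $y_\alpha$, and the radial gauge centered at $y_\alpha$. After dilation by $R^{-1}$, (H2) shows that $H$ is a semiclassical operator with parameter $1/R$ and uniformly smooth coefficients.

Take symbols $\sigma^+,\sigma^-,\sigma^0\in C_c^\infty(\{\frac14<|\xi|<8\})$ with the following properties.

- Their sum is $1$ for $\frac12\le|\xi|\le4$.
- $\sigma^+$ is supported where the angle between $\xi$ and $e_1$ is less than $\vartheta/4$, and $\sigma^-(\xi)=\sigma^+(-\xi)$.
- $\sigma^0$ is supported where $|\xi'|\ge\vartheta/100$.

Put $Q_\alpha^\bullet=\chi_\alpha\sigma^\bullet(D)\tilde\chi_\alpha$ and $Q_k^\bullet=\sum_{\alpha\in\mathcal A_k}Q_\alpha^\bullet$. These operators are uniformly bounded on every $L^p$.

A space-time function is *band-limited* if it is a superposition of the exponentials $e^{-it\omega(\lambda)}$ with $\lambda\in[\frac12,4]$. Let $\mathcal P=\partial_t^2+H$ or $\mathcal P=H-i\partial_t$, respectively. In both cases $\mathcal P$ acts on the time Fourier transform as $H-\lambda^2$.

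**Lemma 4.1.** Let $(q,p)$ be $(\infty,2)$ or a sharp pair for the equation considered. Let $Q=Q_\alpha^\bullet$, and let $\tilde Q=\tilde\sigma(D)\tilde\chi_\alpha$, where $\tilde\sigma\in C_c^\infty$ equals $1$ near the support of $\sigma^\bullet$. If $w$ is band-limited and $\mathcal Pw=G_1+G_2$, then
$$\|Qw\|_{L^qL^p}\lesssim R^{-1/2}\|\tilde Qw\|_{L^2L^2}+R^{-1}\|w\|_{L^2L^2(B_\alpha)}+R^{1/2}\|G_1\|_{L^2L^2(B_\alpha)}+\|G_2\|_{L^{q'}L^{p'}(B_\alpha)} .$$

*Proof.* We use the local Strichartz estimate for smooth coefficients [T1, BGT], with the endpoint from [KT]. It states that
$$\|v\|_{L^qL^p}\lesssim\|\mathcal Pv\|_{L^1L^2+L^{q'}L^{p'}}$$
if $v$ is supported in $B_\alpha$ and in a time interval of length $cR$, and is microlocalized to $|\xi|\sim1$, up to $O(R^{-\infty})$ errors.

Apply it to $\zeta_i(t)Qw$, where $\{\zeta_i\}$ is a partition of unity at scale $cR$. In $L^2L^2$, the commutators with $\mathcal P$ are bounded by $R^{-1}\|\tilde Qw\|+R^{-2}\|w\|$. Use the Cauchy–Schwarz inequality in $t$, and sum over $i$ using $q'\le2\le q$. ∎

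Since $q',p'\le2\le q,p$, these estimates can be square-summed over $\alpha$. For the rest of this section $Q_\alpha=Q_\alpha^+$.

### 4.2. The Hadamard parametrix

Let $\zeta(t)$ be smooth at scale $R$, equal to $1$ for $t\le\eta R$ and to $0$ for $t\ge2\eta R$. Define
$$\mathsf R_\lambda(\mu)=\int_0^\infty\zeta e^{it\lambda}\frac{\sin t\mu}\mu\,dt,\qquad\mathsf C_\lambda(\mu)=\int_0^\infty(2i\lambda\zeta'+\zeta'')e^{it\lambda}\frac{\sin t\mu}\mu\,dt .$$
Integration by parts shows that, for $\mu\ge0$ and every $N$,
$$(\mu^2-\lambda^2)\mathsf R_\lambda=1-\mathsf C_\lambda,\qquad|\mathsf R_\lambda|\lesssim R,\qquad|\mathsf C_\lambda|\lesssim(1+R|\mu-\lambda|)^{-N}.\tag{4.1}$$
We use the same letters for these functions of $\sqrt H$. By finite speed of propagation, $\mathsf R_\lambda Q_\alpha^*$ and $\mathsf C_\lambda Q_\alpha^*$ produce functions supported in $B_\alpha$.

The operator $\mathsf C_\lambda$ is a spectral cluster operator. We apply the Hadamard parametrix and stationary phase as in [S, Lemma 5.1.3], in the dilated chart. This shows that, modulo $O(R^{-\infty})$, its kernel is $R^{-\frac{n+1}2}e^{i\lambda d(x,y)}$ times an amplitude supported where $d\sim\eta R$. The amplitude is uniformly smooth at scale $R$ in $x,y$ and at scale $1$ in $\lambda$.

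Composition with $Q_\alpha^*$ restricts the amplitude to the set where $-\lambda\nabla_yd\in\mathrm{supp}\,\sigma^+$. Here $-\nabla_yd$ is the initial direction of the geodesic from $y$ to $x$. Therefore
$$(\mathsf C_\lambda Q_\alpha^*)(x,y)=R^{-1}e^{i\lambda d}\,\Theta^{-1/2}\mathsf a(x,y,\lambda)+O(R^{-\infty}),\tag{4.2}$$
where $\partial_\lambda^N\mathsf a\in\mathcal S(1)$ for all $N$. The amplitude $\mathsf a$ is supported where $y\in\mathrm{supp}\,\chi_\alpha$, $d\sim\eta R$, and the initial angle with $\partial_r$ is at most $\vartheta/2$. The remainder is supported in $B_\alpha\times B_\alpha$.

### 4.3. Continuation to infinity

**Proposition 4.2.** There are operators $\Psi_k(\lambda)$ and $\mathcal E_k(\lambda)$ with
$$(H-\lambda^2)\Psi_k=\mathsf C_\lambda Q_k^*+\mathcal E_k$$
and the following properties. Both depend only on the restriction of their argument to $\bigcup_{\mathcal A_k}B_\alpha$, and produce functions supported in $\{r>2^{k-1}\}$.

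**(i)** The kernel of $\Psi_k$ is $e^{i\lambda d}\mathsf c(x,y,\lambda)$. It is supported where $x\in\mathcal U_y$, and $|\partial_\lambda^N\mathsf c|\lesssim\ell^{-\frac{n-1}2}$. For $F\in L^2$, the function $\Psi_kF$ is outgoing.

**(ii)** For all $l$, we have $2^{l/2}\|\mathcal E_kF\|_{L^2(X_l)}\lesssim2^{-k}2^{-2\nu l}\|F\|_2$.

*Proof.* Fix $\alpha$ and $y$. On $\mathcal U_y$,
$$(H-\lambda^2)\big(e^{i\lambda d}\Theta^{-1/2}c\big)=e^{i\lambda d}\Theta^{-1/2}\big(-2i\lambda\nabla_Tc+\mathsf Lc\big),\qquad\mathsf L=\Theta^{1/2}H\Theta^{-1/2}.$$
By Lemma 2.4, $\mathsf L$ maps $\mathcal S(1)$ to $\mathcal S(\ell^{-2})$. Solve
$$-2i\lambda\nabla_Tc_0=R^{-1}\mathsf a,\qquad2i\lambda\nabla_Tc_i=\mathsf Lc_{i-1}\quad(1\le i\le M),$$
with $c_i=0$ near $y$. Lemma 2.4 gives $\partial_\lambda^Nc_i\in\mathcal S(R^{-i})$.

Let $\mathsf c$ be the sum over $\alpha\in\mathcal A_k$ of $\Theta^{-1/2}\sum_ic_i$. By Lemma 2.3(iii) it is single-valued, and it extends smoothly by zero. Its size is given by Lemma 2.4. The outgoing property follows from $\nabla d-\nabla r\to0$, from $\ell\to\infty$, and from the formula $\Theta\,\mathrm dd\,\mathrm d\theta$ for the volume form. This proves (i).

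For fixed $\alpha$, the error kernel is $e^{i\lambda d}\Theta^{-1/2}\mathsf Lc_M$, plus the remainder from (4.2). For each $y$, its $L^2(X_l)$ norm in $x$ is at most
$$CR^{-M}2^{l/2}\big(R^{1-b}2^{lb}\big)^{-2}=CR^{-M-1}2^{-l/2}2^{-2\nu(l-k)} .$$
Integration in $y\in B_\alpha$ costs a factor $R^{n/2}$.

The number of balls in $\mathcal A_k$ is not bounded in terms of $R$. However, by Lemma 2.3(ii), a point $x$ is reached only from the $O(1)$ balls that lie near the radial ray through $x$. So the bounds can be square-summed over $\alpha$. Taking $M$ large proves (ii). ∎

## 5. The Strichartz estimates

### 5.1. The frequency localized estimate

**Proposition 5.1.** Let $(q,p)$ be as in Theorem 1.1, with $(B_p)$, or let $(q,p)=(2,\frac{2n}{n-2})$ under the assumptions of Theorem 1.2. If $f=\mathbf 1_{[1,2]}(\sqrt H)f$, then $\|U(t)f\|_{L^qL^p}\lesssim\|f\|_2$.

We begin with some reductions. Let $\rho_0$ be a real even Schwartz function that does not vanish on $[1,2]$ and has $\mathrm{supp}\,\hat\rho_0\subset[-1,1]$. Let $\mathcal M$ be $\rho_0(\sqrt H)$ composed with a smooth time-frequency cutoff. We take this cutoff equal to $1$ for $\lambda\in[1,2]$ and supported where $\lambda\in(\frac12,4)$.

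Since $U(t)f=\mathcal MU(t)\rho_0(\sqrt H)^{-1}f$, it suffices to estimate $\mathcal Mu$ for $u=U(t)f$. The operator $\mathcal M$ has two useful properties.

- By $(B_p)$, it maps $L^2L^2$ to $L^qL^p$.
- For $r(y)\ge4$, the kernel of $\rho_0(\sqrt H)$ is bounded, by interior elliptic regularity, and is supported within distance $1$ of $y$. So in this region $\mathcal M$ maps $L^{q_1}L^{p_1}$ to $L^{q_2}L^{p_2}$ whenever $q_1\le q_2$ and $p_1\le p_2$.

Thus any part of $u$ that is bounded in $L^2L^2$ is harmless. For parts supported in $\{r\ge4\}$ we may assume that $(q,p)$ is sharp.

*The elliptic part.* By ellipticity, $\chi_\alpha u-(Q_\alpha^++Q_\alpha^-+Q_\alpha^0)u$ has $L^2L^2$ norm at most $CR^{-1}\|u\|_{L^2L^2(B_\alpha)}$. The sum over $\alpha$ is harmless, because Corollary 3.2 controls $u/r$.

*The inner part.* If $a\lesssim1$, then $(1-\sum\chi_\alpha)u$ is harmless by Corollary 3.2. If $a\gg1$, cover its support by $O(1)$ balls of radius $ca$. Apply the elliptic estimate and Lemma 4.1 with $R=a$, and then Corollary 3.2.

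*The non-radial part.* On $B_\alpha$ consider the vector fields $Z_i=\partial_i-(\partial_ir)\partial_r$ for $i\ge2$. They are tangent to the level sets of $r$. They differ from $\partial_i$ by $O(\eta)$, and their coefficients have Lipschitz constant $O(1/R)$.

Choose $\tilde\sigma$ supported where $|\xi'|\gtrsim\vartheta\gg\eta$. Then $\|\tilde Qu\|_2\lesssim\sum_i\|Z_i\tilde Qu\|_2$. Commuting $Z_i$ with $\tilde Q$ gives
$$\|\tilde Qu\|_2\lesssim\|\nabla_\perp u\|_{L^2(B_\alpha)}+R^{-1}\|(u,\nabla u)\|_{L^2(B_\alpha)} .$$
Lemma 4.1 and Corollary 3.2 now give $\sum_\alpha\|Q_\alpha^0u\|_{L^qL^p}^2\lesssim\|f\|_2^2$.

*The radial parts.* The map $u\mapsto\bar u(-t)$ changes $A$ to $-A$ and exchanges $Q^+$ with $Q^-$. So only $Q_k=Q_k^+$ remains. By duality we must prove
$$|\langle u,\mathsf g\rangle|\lesssim\|f\|_2\|F_0\|_{L^{q'}L^{p'}},\qquad\mathsf g=\sum_kQ_k^*F,\quad F=\mathcal M^*F_0,\tag{5.1}$$
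for $F_0\in C_c^\infty(\mathbb R\times X)$. The sum over $k$ is finite.

### 5.2. The proof of (5.1)

Let $\mathsf f_k$ be the $L^{q'}L^{p'}$ norm of $F_0$ on $\{2^{k-2}\le r\le2^{k+3}\}$. Then $\sum\mathsf f_k^2\lesssim\|F_0\|_{L^{q'}L^{p'}}^2$. On $\bigcup_{\mathcal A_k}B_\alpha$, both the $L^{q'}L^{p'}$ norm and the $L^2L^2$ norm of $F$ are $O(\mathsf f_k)$.

We let the operators of Section 4, with $R=2^k$, act on the time Fourier transform. Put
$$v_k=\mathsf RQ_k^*F+\Psi_kF,\qquad e_k=\mathcal E_kF .$$
Then $\mathcal Pv_k=Q_k^*F+e_k$.

**Step 1: uniform bounds.** Let $w_0\in L^2L^2$ be band-limited. Apply Lemma 4.1 to $\mathsf R^*w_0$ and to $\mathsf C^*w_0$. By (4.1),
$$\|Q_k\mathsf R^*w_0\|_{L^qL^p}\lesssim2^{k/2}\|w_0\|_{L^2L^2},\qquad\|Q_k\mathsf C^*w_0\|_{L^qL^p}\lesssim2^{-k/2}\|w_0\|_{L^2L^2}.$$
By duality,
$$\|\mathsf RQ_k^*F\|_{L^2L^2}\lesssim2^{k/2}\mathsf f_k,\qquad\|\mathsf CQ_k^*F\|_{L^2L^2}\lesssim2^{-k/2}\mathsf f_k .$$
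Apply Lemma 3.3 to $\Psi_kF$ for each $\lambda$, and use Plancherel's theorem and Proposition 4.2(ii). This gives
$$2^{-l/2}\|v_k\|_{L^2L^2(X_l)}\lesssim\mathsf f_k,\qquad2^{l/2}\|e_k\|_{L^2L^2(X_l)}\lesssim2^{-k}2^{-2\nu l}\mathsf f_k.\tag{5.2}$$
Lemma 4.1 then gives
$$\|Q_jv_k\|_{L^qL^p}\lesssim\mathsf f_k\qquad\text{for all }j.\tag{5.3}$$
The left side vanishes for $j<k-3$. The same argument proves (5.3) for the pair $(\infty,2)$.

**Step 2: almost orthogonality.** Let $j>k+5$, so that $Q_jv_k=Q_j\Psi_kF$. On $X_j$ we have
$$\ell\sim2^{(j+k)/2}\,2^{\nu(j-k)} .$$
Let $W$ be the map $F_0\mapsto Q_jv_k$. We have just proved the first bound below. The second follows from Lemma 3.3 and $\|\mathsf CQ_k^*F\|_{L^2L^2}\lesssim\|F\|_{L^2L^2}$:
$$\|W\|_{L^1L^2\to L^\infty L^2}\lesssim1,\qquad\|W\|_{L^2L^2\to L^2L^2}\lesssim2^{(j+k)/2}.\tag{5.4}$$
Let $K(t,x,y)$ be the space-time kernel of $\Psi_k$, including the time-frequency cutoff.

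*The wave equation.* By Proposition 4.2(i), $|K|\lesssim\ell^{-\frac{n-1}2}\langle t-d\rangle^{-N}$. By Lemma 2.3(i), $d=r(x)+O(2^k)$. Hence
$$|K(t,x,y)|\lesssim\ell^{-\frac{n-1}2}\big(1+2^{-k}|t-r(x)|\big)^{-N}.$$
Put $F_1=\rho_0(\sqrt H)F_0$, restricted to $\bigcup_{\mathcal A_k}B_\alpha$. For $r(x)\sim2^j$, the Cauchy–Schwarz inequality gives
$$|v_k(t,x)|^2\lesssim\ell^{-(n-1)}2^k\int\big(1+2^{-j}|t-t'|\big)^{-N}\|F_1(t')\|_1^2\,dt' .$$
Therefore
$$\|W\|_{L^1L^1\to L^\infty L^\infty}\lesssim\ell^{-\frac{n-1}2},\qquad\|W\|_{L^2L^1\to L^2L^\infty}\lesssim2^{(j+k)/2}\ell^{-\frac{n-1}2}.\tag{5.5}$$
Interpolate (5.4) and (5.5), first in the time exponent and then in the space exponent. For a sharp pair we obtain
$$\|W\|_{L^{q'}L^{p'}\to L^qL^p}\lesssim2^{(j+k)/q}\,\ell^{-2/q}\sim2^{-2\nu(j-k)/q}.$$

*The Schrödinger equation.* Now the phase is $\lambda d-t\lambda^2$, with $d\sim2^j$. Van der Corput's lemma gives $|K|\lesssim2^{-j/2}\ell^{-\frac{n-1}2}$ for $|t|\sim2^j$, and $K$ decays rapidly for other $t$. Hence
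$$\|W\|_{L^2L^1\to L^2L^\infty}\lesssim2^{j/2}\ell^{-\frac{n-1}2}.$$
Interpolating with the second bound in (5.4) gives, for $p=\frac{2n}{n-2}$,
$$\|W\|_{L^2L^{p'}\to L^2L^p}\lesssim2^{\frac2n\left(\frac14-\frac{(n-1)\nu}2\right)(j-k)} .$$
The assumption of Theorem 1.2 allows us to choose $\nu>\frac1{2(n-1)}$, so the exponent is negative.

In both cases, for some $\epsilon>0$ and all $j,k$,
$$\|Q_jv_k\|_{L^qL^p}\lesssim2^{-\epsilon|j-k|}\mathsf f_k.\tag{5.6}$$

**Step 3: the flux at infinity.** Put $v=\sum v_k$ and $e=\sum e_k$, so that $\mathcal Pv=\mathsf g+e$. By (5.6) and Schur's test,
$$|\langle v,\mathsf g\rangle|\lesssim\sum_{j,k}2^{-\epsilon|j-k|}\mathsf f_j\mathsf f_k\lesssim\sum_k\mathsf f_k^2 .$$
Only indices $k\le l+1$ contribute on $X_l$. So (5.2) and Corollary 3.2 give
$$|\langle v,e\rangle|\lesssim\sum_l(l+2)2^{-2\nu l}\sup_k\mathsf f_k^2,\qquad|\langle u,e\rangle|\lesssim\|f\|_2\sup_k\mathsf f_k .$$

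Since $\mathcal Pu=0$, we have $\langle u,\mathcal P(\chi_\rho v)\rangle=0$. Hence
$$|\langle u,\chi_\rho(\mathsf g+e)\rangle|=|\langle u,[H,\chi_\rho]v\rangle|\lesssim\|f\|_2\,\rho^{1/2}\|[H,\chi_\rho]v\|_{L^2L^2}.$$
The time Fourier transform of $v$ is outgoing for almost every $\lambda$. Integrate (3.4) in the time frequency, using dominated convergence, and let $\rho\to\infty$. This yields
$$|\langle u,\mathsf g+e\rangle|\lesssim\|f\|_2\,|\langle v,\mathsf g+e\rangle|^{1/2}\lesssim\|f\|_2\Big(\sum_k\mathsf f_k^2\Big)^{1/2}.$$
This proves (5.1), and hence Proposition 5.1. ∎

### 5.3. The proof of Theorems 1.1 and 1.2

Let $f_k=\mathbf 1_{[2^k,2^{k+1})}(\sqrt H)f$. By scaling, Proposition 5.1 gives $\|U(t)f_k\|_{L^qL^p}\lesssim2^{ks}\|f_k\|_2$, with $s=0$ in the Schrödinger case.

The space $X$ need not be doubling, so we sum using Littlewood–Paley theory in time. The functions $U(t)f_k$ have time frequencies in disjoint lacunary intervals. The space $L^p$ is UMD, and $L^qL^p$ has type $2$. The vector-valued Littlewood–Paley inequality [HNVW, Chapter 5] therefore gives
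$$\|U(t)f\|_{L^qL^p}^2\lesssim\sum_k\|U(t)f_k\|^2_{L^qL^p}.$$
This proves (1.1) for one sign, and the other sign follows by time reversal. It also proves (1.3) for $q=2$. The rest of (1.3) follows by interpolation with conservation of mass.

Conversely, suppose that (1.1) holds. Bernstein's inequality in time gives $\|f_k\|_p\lesssim2^{k(s+1/q)}\|f_k\|_2$. Summing over $k$ gives $(B_p)$.

Finally, (1.1) and its dual give (1.2) without the restriction $\tau<t$. If $q=2$, then $s\ge\frac{n+1}{2(n-1)}>\frac12$. So $q$ and $\tilde q$ are not both equal to $2$, and the Christ–Kiselev lemma [CK] applies. ∎

### 5.4. The proof of Corollary 1.3

In case (a), the radial curvature vanishes and $S=1/r$.

In case (d), use the normal form of [BM]. The radial curvature is $o(r^{-2})$ and $rS\to1$, so we may take $a$ large.

In case (b), Sturm comparison shows that $o$ has no conjugate points. Hence $\exp_o$ is a covering map, and so it is a diffeomorphism. We remove $o$ and take $a=0$. This changes nothing, since a point has zero capacity.

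In case (c), let $\epsilon$ bound $C_\alpha$ for $|\alpha|\le2$. Along a unit speed geodesic, $(|x|^2)''\ge2-C\epsilon$. So geodesics from the origin satisfy $|\gamma(\sigma)|\ge\sigma/2$, and (b) applies with $\kappa=C\epsilon$. ∎

## 6. Optimality of the curvature assumptions

### 6.1. The proof of Theorem 1.4(i)

Fix $\frac14<\kappa_0<\kappa$. Let $\varphi_0$ be a radial mollification of $\frac{\kappa_0}2(1-|z|^2)_+$ on $\mathbb R^{n-1}$, at a small scale. Then $\mathrm{Hess}\,\varphi_0\ge-\kappa_0$ everywhere, and $\varphi_0=\varphi_0(0)-\frac{\kappa_0}2|z|^2$ near $0$.

Let $0\le\chi\le1$ vanish for $x_1\le1$ and equal $1$ for $x_1\ge2$. Put
$$g=\mathsf b^2dx_1^2+|dx'|^2,\qquad\mathsf b=1+\epsilon^2\chi(x_1)\,\varphi_0\Big(\frac{x'}{\epsilon x_1}\Big).$$
This metric is a symbol of order zero, so (H2) holds.

The only nonzero curvature components are $-\mathsf b^{-1}\partial_i\partial_j\mathsf b$ with $i,j\ge2$. Hence all sectional curvatures are at most $\kappa_0(1+C\epsilon^2)|x|^{-2}$. The Christoffel symbols are $O(\epsilon/|x|)$, so $(|x|^2)''\ge2-C\epsilon$ along unit speed geodesics. For small $\epsilon$, the metric is therefore non-trapping and satisfies the assumptions of Corollary 1.3(b) with the constant $\kappa$.

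Put $\sigma=(1+\epsilon^2\varphi_0(0))x_1$. In a cone around the axis, for $x_1\ge2$,
$$g=\Big(1-\frac{\kappa_2|x'|^2}{2\sigma^2}\Big)^2d\sigma^2+|dx'|^2,\qquad\kappa_2\ge\kappa_0>\tfrac14 .$$
Let $\gamma=\frac12+i\sqrt{\kappa_2-1/4}$, so that $\gamma^2-\gamma+\kappa_2=0$. Define
$$\varphi=\sigma-t+\frac{\gamma|x'|^2}{2\sigma},\qquad\mathsf a=\sigma^{-\gamma(n-1)/2}.$$
A direct computation, with complex bilinear products, gives
$$\nabla\varphi\cdot\nabla\varphi=1+O(|x'|^4),\qquad2\nabla\varphi\cdot\nabla\mathsf a+\mathsf a\Delta\varphi=O(|x'|^2).$$

Let $\Phi(z)=\int e^{i\xi z}\phi(\xi)\,d\xi$, with $0\ne\phi\in C_c^\infty(1,2)$. This function decays rapidly in the closed upper half-plane. For $10\le t\le T$, set
$$u=\chi_1(\sigma-t,x')\,\mathsf a\,\Phi(\lambda\varphi),$$
where $\chi_1$ is a fixed cutoff to a small neighborhood of $0$. Then $u$ is concentrated where $|\sigma-t|+|x'|^2/t\lesssim\lambda^{-1}$.

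Let $(q,p)$ be sharp. Then $s=\frac{n+1}2(\frac12-\frac1p)\in(0,1)$. As $\lambda\to\infty$ with $T$ fixed,
$$\|u(t)\|_p=(c_p+o(1))\,\lambda^{-\frac{n+1}{2p}}\,t^{-1/q},\qquad\|(\partial_t^2-\Delta_g)u(t)\|_2\le C_T\lambda^{-\frac{n+1}4},$$
with $c_p>0$.

Sobolev norms of order between $-1$ and $1$ are equivalent to the Euclidean ones. Compactly supported $L^2$ functions lie in $\dot H^{-1}$. Also, $\partial_tu=-\partial_\sigma u$ up to an error of size $\lambda^{-\frac{n+1}4}$ in $L^2$. By interpolation, the data at $t=10$ have $\dot H^s\times\dot H^{s-1}$ norm at most $C\lambda^{-\frac{n+1}{2p}}$, with $C$ independent of $T$.

If (1.1) held, Duhamel's formula would give
$$\big(\log(T/10)\big)^{1/q}\le C+C_T\lambda^{-s}+o(1).$$
Letting $\lambda\to\infty$ and then $T\to\infty$ gives a contradiction. ∎

### 6.2. The proof of Theorem 1.4(ii)

Let $\chi\ge0$ be smooth, and positive exactly on $(1,2)$. On $\mathbb R^n$ take $g=dr^2+f(r)^2d\theta^2$, where
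$$f(0)=0,\qquad f'(0)=1,\qquad f''=f\sum_jL_j^2R_j^{-2}\chi(r/R_j).$$
Since $f''\ge0$ and $f'\ge1$, this is a Cartan–Hadamard manifold.

We choose the parameters inductively. The slope $A_j$ of $f$ on $[2R_{j-1},R_j]$ is determined by the earlier choices. We choose $L_j$ large in terms of $A_j$ and $j$. Then we choose $R_j\ge8R_{j-1}$ so large that $\Omega\ge e^{L_j}$ on $[R_j,\infty)$.

On $[R_j,R_{j+1}]$ we have $|\partial_r^k\log f|\le C_kL_j^kr^{-k}$ for $k\ge1$. Hence
$$|\nabla^k\mathrm{Rm}|\le C_kL_j^{k+2}r^{-2-k}\le C_k'\,\Omega(r)\,r^{-2-k}.$$

Rescale so that $R_j=1$. Then $\mathrm{Vol}\{r\le1\}\le CA_j^{n-1}$. On radial functions, $-\Delta$ is conjugate to $-\partial_r^2+W$, where
$$W=\frac{n-1}2\,\frac{f''}f+\frac{(n-1)(n-3)}4\Big(\frac{f'}f\Big)^2\ge L_j^2\chi .$$
Also $W\le C$ on $[\frac12,1]$.

Let $v$ be the normalized Dirichlet ground state on $(0,\frac32)$, with eigenvalue $\lambda^2$. Then $\lambda\sim1$ and $\int(|v'|^2+L_j^2\chi|v|^2)\le C$. As $L_j\to\infty$, it follows that $v\to0$ in $L^2(1,\frac32)$, uniformly in the other parameters. By the equation, $v\to0$ in $H^1(1.2,1.4)$ as well.

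Cutting off $v$ on $(1.2,1.4)$ gives a unit vector $u$ with
$$\|(\Delta+\lambda^2)u\|_2\le\epsilon,\qquad\|u\|_{L^2(r\le1)}\ge1-\epsilon,$$
where $\epsilon\to0$ as $L_j\to\infty$.

Let $u_0$ be the spectral projection of $u$ to $\{|-\Delta-\lambda^2|\le\sqrt\epsilon\}$. Then $\|u-u_0\|_2\le\sqrt\epsilon$, and $\|u_0\|_{\dot H^s}\sim1$. For either equation,
$$\|U(t)u_0\|_{L^2(r\le1)}\ge\tfrac12\qquad\text{for }|t|\le c\,\epsilon^{-1/2}.$$
By Hölder's inequality, $\|U(t)u_0\|_{L^qL^p}\gtrsim\epsilon^{-1/(2q)}A_j^{-(n-1)/2}$.

Choose $L_j$ so large that $\epsilon\le(jA_j^{n})^{-j}$. Then this lower bound tends to infinity for every $q<\infty$. The estimates (1.1) and (1.3) are scale invariant, so they fail. ∎
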